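# A short proof that subadditive agents can get a constant fraction of their maximin shares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seddighin and Seddighin proved that $n$ agents with subadditive valuations can each be given a $1/O((\log\log n)^2)$ fraction of their maximin share. Later work improved this to $1/O(\log^* n)$. We give a short, self-contained proof of a stronger statement: each agent can be given $1/630$ of her maximin share, for every $n$. Agents place random bids on the items, and an agent who loses bids again. A double-sampling argument shows that this process can end with everyone winning.

## 1. Introduction

There are $n$ agents and a set $M$ of $m\ge1$ indivisible items. Agent $i$ has a valuation $v_i:2^M\to\mathbb R_{\ge0}$. Throughout, valuations are *monotone* ($v_i(S)\le v_i(T)$ for $S\subseteq T$) and *subadditive* ($v_i(S\cup T)\le v_i(S)+v_i(T)$). The *maximin share* [2] of agent $i$ is
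$$\mathrm{MMS}_i=\max_{(P_1,\dots,P_n)}\ \min_j v_i(P_j),$$
where the maximum is over partitions of $M$ into $n$ parts. An *allocation* is a tuple $(A_1,\dots,A_n)$ of pairwise disjoint subsets of $M$. It is *$\rho$-MMS* if $v_i(A_i)\ge\rho\,\mathrm{MMS}_i$ for every $i$. Logarithms are to base 2.

### Previous results

Ghodsi et al. [7] showed that $\rho=\Omega(1/\log m)$ is always achievable, and that no $\rho>1/2$ can be guaranteed. The known guarantees in terms of $n$ are as follows.

| Authors | Guarantee $\rho$ |
|---|---|
| Seddighin and Seddighin [13] | $\Omega(1/(\log n\log\log n))$ |
| Feige and Huang [5] | $1/(14\log n)$ |
| Seddighin and Seddighin [14] | $1/(432000(\log\log n)^2)$ |
| Feige [4] | $1/(8\log\log n)$ |
| Li and Sun [9] | $1/(8(1+\log^* n))$ |

The existence of a constant guarantee is stated as an open problem in [4, 9, 10].

The proofs of the last three bounds all have three stages.

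1. **Serve most of the agents.** In [14] this is done by extending Feige's rounding on graphs of large girth [3]. MacRury et al. [10] gave a simpler proof of that step using Brouwer's theorem. Li and Sun [9] strengthened the step by proving a minimax bidding lemma and amplifying it.
2. **Iterate.** The remaining agents are served in further rounds, each using a fresh copy of all the items. This produces overlapping bundles.
3. **Make the bundles disjoint.** In [14] this uses subadditive concentration, approximation by additive functions, and matchings. Feige [4] gave a simpler and stronger rounding theorem, based on picking games on multigraphs. It is also the last step in [9].

### What is new

**Theorem 1.** *Every instance with monotone subadditive valuations has a $\frac1{630}$-MMS allocation.*

This implies the main theorem of [14] with its explicit constant, since $432000(\log\log n)^2>630$ for all $n\ge3$. It also settles the open problem above. A standard reduction (Section 3) derives it from the following statement.

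**Theorem 2.** *Suppose that each of $n$ agents has $210n$ pairwise disjoint sets of items, each worth at least $2$ to her. Then some allocation gives every agent value at least $1$.*

The proof of Theorem 2 consists of two short lemmas and a union bound.

Lemma 3 is a variant of the bidding lemma of Li and Sun [9], who adapted a minimax argument of Neogi, Pashkovich and Swamy [12]. The underlying trick of bidding an independent copy of the opposing prices appears in Feldman, Fu, Gravin and Lucier [6]. We prove the lemma in full.

The new part is Lemma 4 and its application to a rebidding process. Together they replace the amplification in stage 1 and all of stages 2 and 3. No item is ever copied, so no rounding theorem is needed. The proof of Lemma 4 adapts the double-sampling method of Vapnik and Chervonenkis [15] and Haussler and Welzl [8]. Drawing all retries in advance and counting the possible records of a long run is in the spirit of Moser and Tardos [11].

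Apart from the inequalities of Markov and Jensen, we use only von Neumann's theorem on finite zero-sum games.

**Minimax theorem.** *Let $\mathcal B,\mathcal P$ be nonempty finite sets, let $u:\mathcal B\times\mathcal P\to\mathbb R$, and let $c\in\mathbb R$. Suppose that for every distribution $\pi$ on $\mathcal P$ there is a distribution $\mu$ on $\mathcal B$ with $\mathbb E_{\mu\times\pi}\,u\ge c$. Then there is a single $\mu$ with $\mathbb E_{b\sim\mu}\,u(b,p)\ge c$ for all $p\in\mathcal P$.*

## 2. Proof of Theorem 2

Put $B=35n$, so that each agent has $6B$ disjoint sets of value at least $2$. Write $|x|$ for the sum of the coordinates of a nonnegative vector $x$.

A *bid* is a vector $b\in\mathbb Z_{\ge0}^M$ with $|b|\le m$. A *table* is a finite list of bids, each owned by an agent. An agent may own several bids.

A bid on a table *takes* the items on which it strictly exceeds the sum of all the other bids, including other bids of the same owner. The bid *wins* if the set it takes is worth at least $1$ to its owner. Otherwise it *loses*. Two facts are immediate.

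**(a)** Different bids on a table take disjoint sets.

**(b)** A losing bid still loses after more bids are added to the table.

By (a), it suffices to find a table on which every agent owns a winning bid.

### One random bid often wins

**Lemma 3.** *Each agent $i$ has a distribution $\mu_i$ on bids with the following property. If she adds a bid drawn from $\mu_i$ to any fixed table of fewer than $B$ bids, then it wins with probability at least $1/3$.*

*Proof.* The sum of the bids already on the table lies in the finite set
$$\mathcal P=\{p\in\mathbb Z_{\ge0}^M:\ |p|\le(B-1)m\}.$$
Say that a vector $b$ *beats* $p$ if $v_i(\{g\in M:b_g>p_g\})\ge1$. By the minimax theorem, it suffices to show that for each distribution $\pi$ on $\mathcal P$, some random bid independent of $p\sim\pi$ beats $p$ with probability at least $1/3$.

Independently draw $p\sim\pi$, $q\sim\pi$, and a uniformly random set $S$ among the agent's $6B$ disjoint sets. Define
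$$b_g=\begin{cases}q_g+1&\text{if }g\in S,\\ 0&\text{otherwise.}\end{cases}$$
Then $\{g:b_g>p_g\}$ is the first of the two sets
$$\{g\in S:q_g\ge p_g\},\qquad \{g\in S:p_g\ge q_g\}.$$
Their union is $S$, so by subadditivity at least one of them is worth at least $1$. The two sets have the same distribution. Hence $b$ beats $p$ with probability at least $1/2$.

Each item lies in $S$ with probability at most $1/(6B)$, so
$$\mathbb E|b|\le\frac{\mathbb E|q|+m}{6B}\le\frac m6 .$$
By Markov's inequality, $|b|>m$ with probability at most $1/6$. In that case replace $b$ by the zero vector. The result is always a bid, is independent of $p$, and beats $p$ with probability at least $1/2-1/6=1/3$. ∎

### Many random bids rarely all lose

Bids on the same table compete, so their losses are not independent. Nevertheless, fact (b) forces an exponential bound.

**Lemma 4.** *Let $X$ be a table of $s$ independent random bids with fixed owners, each drawn from its owner's distribution $\mu_i$. Mark $t$ of the $s$ positions in advance, and suppose that $s+t\le B$. Then the probability that all $t$ marked bids lose is at most $2^{-t/3}$.*

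*Proof.* Let $E$ be the event that all marked bids lose on $X$. Pair each marked bid with a *twin*: a new independent bid with the same owner and the same distribution. Let $X^+$ be the table consisting of $X$ and the $t$ twins. Let $W$ be the number of pairs containing at least one bid that wins on $X^+$. We show that
$$2^{t/3}\Pr(E)\ \le\ \mathbb E\big[\mathbf 1_E\,2^W\big]\ \le\ 1 .$$

*Left inequality.* The table $X^+$ has at most $B$ bids. By Lemma 3, each twin wins on $X^+$ with probability at least $1/3$, conditionally on all the other bids. Hence $\mathbb E[W\mid X]\ge t/3$, and Jensen's inequality gives $\mathbb E[2^W\mid X]\ge2^{t/3}$. Multiply by $\mathbf 1_E$, which is determined by $X$, and take expectations.

*Right inequality.* The two members of a pair are independent and identically distributed. We may therefore first draw all $s+t$ bids, and only then toss an independent fair coin for each pair to decide which member belongs to $X$.

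Condition on the drawn bids. This determines which of them win on $X^+$, and so it determines $W$. By (b), the event $E$ requires every coin to select a member that loses on $X^+$. In each of the $W$ pairs containing a winner, this has probability at most $1/2$. So the conditional probability of $E$ is at most $2^{-W}$. Multiply by $2^W$ and take expectations. ∎

### Losers bid again

Put $t=17n$. For each agent $i$, draw bids $b^{i,0},b^{i,1},\dots,b^{i,t}$ from $\mu_i$, with all draws independent. For $y\in\mathbb Z_{\ge0}^n$ with $|y|\le t$, let $X_y$ be the table of all bids $b^{i,j}$ with $0\le j\le y_i$. Start from $y=0$ and run the following process.

> While $|y|<t$ and the latest bid $b^{i,y_i}$ of some agent $i$ loses on $X_y$, choose one such $i$ and increase $y_i$ by one.

Old bids stay on the table. If the process stops with $|y|<t$, then every agent owns a winning bid, and we are done.

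Otherwise it stops at some $y$ with $|y|=t$. Each superseded bid was losing when it was superseded, so by (b) the following event holds:
$$E_y:\qquad\text{all $t$ bids $b^{i,j}$ with $j<y_i$ lose on $X_y$.}$$

For each *fixed* $y$ with $|y|=t$, the event $E_y$ is defined without reference to the process, and $X_y$ consists of $s=n+t$ independent bids. Since $s+t=35n=B$, Lemma 4 gives $\Pr(E_y)\le2^{-17n/3}$. The number of such vectors $y$ is
$$\binom{t+n-1}{n-1}\le\binom{18n}{n}\le(18e)^n<50^n .$$
As $50^3=125000<131072=2^{17}$, the union bound gives
$$\Pr\Big(\bigcup_{|y|=t}E_y\Big)\le\big(50\cdot2^{-17/3}\big)^n<1 .$$
So with positive probability the process stops with $|y|<t$. This proves Theorem 2. ∎

## 3. Proof of Theorem 1

We first remove large items in the standard way [1, 7]. While some remaining agent $i$ has a set of at most one remaining item worth at least $\mathrm{MMS}_i/630$ to her, give her that set and remove both the agent and the set. Here $\mathrm{MMS}_i$ always refers to the original instance.

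Suppose that $r\ge1$ agents remain, as otherwise we are done. Each has a positive maximin share, since an agent with share zero accepts the empty set. Rescale their valuations so that $\mathrm{MMS}_i=630$. Every set of at most one remaining item is then worth less than $1$ to each of them. At most $n-r$ items were removed, so each remaining agent still has $r$ intact parts of her maximin partition, each worth at least $630$.

Fix such an agent and such a part. Repeatedly cut from the part an inclusion-minimal subset of value at least $2$. By minimality and subadditivity, each such piece is worth less than $2+1=3$. After $j\le209$ cuts, subadditivity shows that the remainder is worth at least $630-3j\ge3$, so another cut is possible. Thus each intact part yields $210$ disjoint pieces.

Each of the $r$ remaining agents now has $210r$ disjoint sets of remaining items, each worth at least $2$ to her. By Theorem 2, the remaining items can be allocated so that each of these agents receives value at least $1=\mathrm{MMS}_i/630$. ∎

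**Remark.** Theorem 1 is an existence result, and we make no claim about computing the distributions $\mu_i$ efficiently. The constant $630$ was chosen for easy arithmetic. The bounds of [4, 9] tend to zero as $n$ grows, but they are numerically better for every $n$ of practical size.
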